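\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem*{maincor}{Corollary \ref{cor:main}}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sp}{Sp}

\title[Hyperk\"ahler manifolds of large dimension]{Lagrangian fibrations on hyperk\"ahler manifolds of large dimension}
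\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every hyperk\"ahler manifold of sufficiently large dimension with $b_2\geq5$ is a deformation of a Hilbert scheme of points on a K3 surface or of a generalised Kummer variety. Apart from these two series there are therefore only finitely many deformation types with $b_2\geq 5$, in all dimensions taken together.
\end{abstract}

\subjclass[2020]{14J42, 53C26, 14D06, 14H40.}
\keywords{hyperk\"ahler manifold, Lagrangian fibration, Prym variety}
\maketitle

\section{Introduction}

Let $X$ be a hyperk\"ahler manifold of dimension $2n$, always assumed compact and irreducible. Beauville asked whether every Lagrangian torus in $X$ is a fibre of a Lagrangian fibration. Greb, Lehn and Rollenske confirmed this for fourfolds \cite{GLR} and for non-projective manifolds \cite{GLR1}, and the general case is due to Hwang--Weiss \cite{HW} and Matsushita \cite{Mat}. The hyperk\"ahler SYZ conjecture, which motivated the question, has now been proved as well \cite{EM,OA1}. Hence every $X$ with $b_2(X)\geq5$ deforms to a manifold fibred by Lagrangian tori. The purpose of these fibrations has always been classification, see \cite{Saw}:

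\begin{question}
Which hyperk\"ahler manifolds admit a Lagrangian fibration after deformation?
\end{question}

The known examples are Beauville's two series, of $K3^{[n]}$-type and of generalised Kummer type, and O'Grady's manifolds in dimensions six and ten. In each fixed dimension there are finitely many deformation types \cite{EFGMS}. A classification of fourfolds with $b_2\geq5$ has been announced, see the introduction of \cite{FWZ4}. For $n\geq10$, Fu, Wang and Zheng \cite{FWZ} proved that $b_2\leq23$, with equality only for $K3^{[n]}$-type. We show that there is no third series.

\begin{mainthm}
There is an integer $n_0$ such that every hyperk\"ahler manifold of dimension $2n\geq2n_0$ with $b_2\geq5$ is of $K3^{[n]}$-type or of generalised Kummer type.
\end{mainthm}

\begin{maincor}
\emph{(i)} Outside the two series there are only finitely many deformation types of hyperk\"ahler manifolds with $b_2\geq5$.

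\emph{(ii)} Nagai's conjecture holds for all projective degenerations of hyperk\"ahler manifolds of dimension at least $2n_0$, with no assumption on $b_2$.
\end{maincor}

The closest earlier work is \cite{FWZ}. We use its results on lines in the base, recalled in Section~\ref{sec:prelim}. The plan of Section~\ref{sec:surface} also comes from there: find a root system, use cup products to obtain a curve in each fibre, and assemble the tangent directions of these curves into a surface. That paper carries out the plan for $b_2\geq23$. We give proofs that work for $b_2\geq5$, and find that the fibres are isogenous to Jacobians or Prym varieties of curves on a K3 or abelian surface, up to a constant factor.

For small $b_2$ this leaves infinitely many series of candidates. The standard compactifications of Prym fibrations are usually singular \cite{MT,ASF}, but we have to exclude every torsor under every isogenous abelian scheme. The smoothness of $X$ enters through Proposition~\ref{prop:crit}, a restriction on invariant vanishing cycles which holds at arbitrarily singular fibres. It is modelled on the unimodularity of smooth hypertoric varieties \cite{BD}. To violate it we move the surface to a special period, where there are curves not preserved by the involution, and then deform these curves back. This manoeuvre goes back to Mori and Mukai \cite{MM}. Special periods and integral vanishing cycles are also used in \cite[Sect.~7]{FWZ} to exclude double planes.

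The theorem falls short of a full classification. The integer $n_0$ comes from a compactness argument and is not computed, and the cases $b_2=3,4$ are not treated.

\section{Preliminaries and notation}\label{sec:prelim}

Throughout, $b_2(X)\geq5$ and $n$ exceeds an absolute constant, which we increase when necessary.

\subsection{Very general Lagrangian fibrations}
By Meyer's theorem and \cite{EM,OA1}, a deformation of $X$ has a Lagrangian fibration $f\colon X\to P$, and $P=\PP^n$ by \cite{OA2}; see also \cite[Sect.~2.1]{FWZ}. We replace $f$ by a very general projective deformation \cite[Lem.~2.1]{FWZ}. Then $\rho(X)=2$, so the preimage of every prime divisor of $P$ is irreducible. The transcendental part $T\subset H^2(X,\Q)$ has dimension $b_2-2\geq3$ and a very general period.

Let $\Delta\subset P$ be the discriminant, $U$ its complement, and $A\to U$ the abelian scheme of translations of the fibres. Let $\Lambda\subset V$ be the local systems with fibres $H_1(A_x,\Z)\subset H_1(A_x,\Q)$. We identify $V$ with its dual by a polarisation $\theta$. For a meridian $\mu$ around $\Delta$, write $\Lambda_\mu$ for the saturation of $(\mu-1)\Lambda$ in $\Lambda$. The following is due to Kim, Oguiso and Shinder \cite{KOS,Kim}; compare \cite[Lem.~2.2]{FWZ}, \cite[Sects.~2.2 and~4.1]{FWZ4} and \cite{KV}.

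\begin{enumerate}
\item[(F1)] The class of $f^*\cO(1)$ is primitive. Over a general point of any component of $\Delta$ the fibre is reduced, of type I, II, III or IV, and its first homology is $\Lambda/\Lambda_\mu$. In type I, $\mu$ is a transvection. In the other types $\mu-1$ has rank two, $\mu$ has eigenvalues $e^{\pm2\pi i\nu}$ with $\nu=\frac16,\frac14,\frac13$, and the periods grow like the power $-\nu$ of the distance to $\Delta$.
\end{enumerate}

\begin{lem}\label{lem:noniso}
The fibration $f$ is not isotrivial.
\end{lem}
\begin{proof}
Otherwise the monodromy group is finite, and it acts on the flat Hodge bundle as a group generated by complex reflections of order at least three. The canonical extension of this bundle is $T_P$ \cite{BS}, which is indecomposable, so the action is irreducible. By the Shephard--Todd classification this forces $n\leq4$.
\end{proof}

\subsection{Lines in the base}
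In \cite[Sects.~2 and 3]{FWZ} it is assumed that $b_2\geq7$. In the proofs of the following three statements this assumption is used only to exclude isotrivial fibrations. By Lemma~\ref{lem:noniso} they hold in our setting.

\begin{enumerate}
\item[(F2)] \cite[2.2, 2.4, 2.5]{FWZ} The period map of $V$ is generically finite, its monodromy is Zariski dense in $\Sp_{2n}$, and $\IH^1(P,V)\cong T$.
\item[(F3)] \cite[2.6, 2.7]{FWZ} For a general line $\ell$ we have $\IH^1(\ell,V)=T\oplus W$. As $\ell$ varies, $W$ has finite monodromy group $G$, which acts absolutely irreducibly if $W\neq0$.
\item[(F4)] \cite[3.1--3.3, 3.5]{FWZ} Call the points of the associated $G$-cover of the Grassmannian \emph{marked lines}. Each $s$ in a lattice of $W$ defines a section of $A$ over every general marked line, additively and equivariantly in $s$. For very general $x$ the marked lines through $x$ form an integral normal $G$-cover $D_x\to\PP^{n-1}$. Evaluation at $x$ is a morphism $e_s\colon D_x\to A_x$, nonconstant for $s\neq0$. The local system $x\mapsto\IH^3(\PP^{n-1},W)$ is, up to Tate twist, a summand of the sum of $V$ and a constant system.
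\end{enumerate}

We need two complements. First, write the section in (F4) locally as $\sum u_i\,dx_i$, using $A=T^*U/\Lambda$. The closed form $\sum du_i\wedge dx_i$ on the universal marked line is pulled back from a form $\tau_s$ on the space of marked lines \cite[proof of Lem.~3.3]{FWZ}. Second, let $\cV$ be the logarithmic extension of $V\otimes\cO_U$, defined outside codimension two, whose residues have eigenvalues in $(-\frac12,\frac12)$. It is self-dual. As $\nu<\frac12$, its Hodge bundle is $T_P$ by \cite{BS}, so there is an exact sequence
\begin{equation}\label{eq:V}
0\to T_P\to\cV\to\Omega^1_P\to0.
\end{equation}

\section{The surface attached to a Lagrangian fibration}\label{sec:surface}

\subsection{A root system}

\begin{lem}\label{lem:nonlinear}
The discriminant is not a union of hyperplanes.
\end{lem}
\begin{proof}
We first show that $\deg\Delta\leq96(n+1)$. On a general line, $n+1=\deg T_P=\lambda+\sum\nu$, where $\lambda$ is the stable height of $A$ and the sum runs over the fibres of types II--IV. The scheme $(A\times A^\vee)^4$ is principally polarised and has height $8\lambda$. Twelve times the Hodge class minus the boundary is nef on the perfect cone compactification \cite{SB}. Hence there are at most $96\lambda$ fibres of type~I, and the bound follows.

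Suppose that all components of $\Delta$ are hyperplanes. For large $n$ there is then a nonzero quadric $Q\in\operatorname{Sym}^2\C^{n+1}$ through the corresponding points of $P^\vee$. Pull $\cV$ back to $\C^{n+1}$. By \eqref{eq:V} each constant vector field $v$ defines a section $s_v$, homogeneous of degree $-1$, and $\nabla_us_v=\nabla_vs_u$ because the symplectic form is closed. By this symmetry, the polar part of $\nabla_us_v$ along a component $\{\xi=0\}$ is $\xi(u)\xi(v)w/\xi$, with $w$ independent of $u,v$. So $\sum Q_{ij}\nabla_is_j$ has no poles. It is a section of $\cV(-2)$, and vanishes by \eqref{eq:V}. Thus $Q(\partial)$ kills every $s_v$.

Let $M$ be the minimal extension of our connection to $\C^{n+1}$. It is the socle of the maximal extension, in which the sections killed by a power of $Q(\partial)$ form a nonzero submodule. So the Fourier transform of the simple module $M$ is supported in $\{Q=0\}$. It has the same characteristic variety as $M$ \cite{Bry}, a union of conormal bundles of linear subspaces. Its support is therefore a proper linear subspace, and $M$ is pulled back under a linear projection. This contradicts the generic finiteness of the period map.
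\end{proof}

\begin{lem}\label{lem:roots}
The space $W$ is nonzero and is spanned by a $G$-stable root system.
\end{lem}
\begin{proof}
Let $\mu$ be a meridian of a nonlinear component of $\Delta$, and let $g\in G$ be the monodromy around a general line tangent to this component. By the Thom--Sebastiani formula, the vanishing cycles of this degeneration form the space $(\mu-1)V$ with monodromy $-\mu$. As $g$ has finite order, (F1) shows that it is a reflection or a plane rotation of order $3$, $4$ or $6$.

Choose a $G$-invariant lattice $W_\Z$ and scalar product. If $g$ is a rotation, we may assume that its order is $3$ or $4$. Then $N=(g-1)W_\Z$ is a hexagonal or square lattice, and $W_\Z$ projects orthogonally onto $(g-1)^{-1}N$. The reflection in a shortest vector of $N$ acts trivially on $(g-1)^{-1}N/N$, hence preserves $W_\Z$. So in all cases the reflections preserving $W_\Z$ define a nonempty $G$-stable root system. It spans $W$ by (F3).
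\end{proof}

\subsection{Curves in the fibres}

\begin{prop}\label{prop:curve}
For some $s\in W$ the image of $e_s$ is a curve.
\end{prop}
\begin{proof}
We compute on a resolution of $D_x$. For $a\in H^1(A_x,\C)$, viewed as an invariant form, put $a_s=e_s^*a$. Put $\eta_s=e_s^*\theta$, and let $h$ be the pullback of the hyperplane class of $\PP^{n-1}$. The image of $H^3(D_x)$ in the cohomology of the resolution is a subquotient of $\IH^3(D_x)$. By (F2) and (F4), every $G$-equivariant cup product expression which is linear in $s\in W$ and in each of $a,b,c$ therefore equals
\begin{equation}\label{eq:cup}
h\cdot\bigl(k_1\theta(a,b)c+k_2\theta(b,c)a+k_3\theta(c,a)b\bigr)_s
\end{equation}
for some constants $k_i$. We will pass from classes to forms by positivity: a semipositive form is zero if its integral against a power of $h$ is zero. The irreducible components of the root system are permuted transitively by $G$. Let $r$ be their rank.

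\emph{Case 1: $r=1$, or the type is $B_r$, $C_r$ or $D_r$ with $r\geq9$.} Here $G$ permutes an orthogonal basis $\{\varepsilon\}$ of $W$ up to sign. Apply \eqref{eq:cup} to $\sum_\varepsilon\langle s,\varepsilon\rangle a_\varepsilon b_\varepsilon c_\varepsilon$. For holomorphic $a,b,c$ we get $a_\varepsilon b_\varepsilon c_\varepsilon=0$, so $e_\varepsilon$ has rank at most two. We also get $\eta_\varepsilon a_\varepsilon=kha_\varepsilon$ for a constant $k$. Then $0=\eta_\varepsilon^2a_\varepsilon=k^2h^2a_\varepsilon$, whence $k=0$. So $\eta_\varepsilon a_\varepsilon\bar a_\varepsilon=0$, and $e_\varepsilon$ has rank one.

\emph{Case 2: $2\leq r\leq8$.} Let $W'$ be the span of a component, and put $(ab)'=\sum_ta_tb_t$, where $t$ runs through an orthonormal basis of $W'$. Apply \eqref{eq:cup} to the expression which equals $(ab)'c_s$ for $s\in W'$, and similarly on the other components. It gives $(a\bar a)'a_s=k\,\theta(a,\bar a)\,ha_s$ for $s\in W'$. Let $a$ be a general holomorphic form. Then
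\begin{equation}\label{eq:eight}
\text{the forms $a_s$, $s\in W'$, span at each point a space of dimension $\leq8$.}
\end{equation}
Hence $((a\bar a)')^8a_s=0$, and $k=0$. By positivity $a_t\wedge a_s=0$ for all holomorphic $a$ and all $s,t\in W'$.

Take $s,t$ independent and write $a_t=\varphi_aa_s$. Polarising gives $(\varphi_a-\varphi_b)\,a_s\wedge b_s=0$. If $e_s$ had rank at least two, $\varphi=\varphi_a$ would be independent of $a$, and $d\varphi\wedge a_s=0$ would make it constant. Then $t-\varphi s$ would lie in $\{w\in W_\C: a_w=0\text{ for all holomorphic }a\}$. This is a proper $G$-stable subspace, hence zero. So $e_s$ has rank one.

\emph{Case 3: the type is $A_r$ with $r\geq9$.} Let $\varepsilon_0,\dots,\varepsilon_r\in W'$ be the weights of the standard representation. Their union over all components is $G$-stable up to sign. Write $a_i$ for $a_{\varepsilon_i}$. The expression used in Case~1, evaluated on $\varepsilon_i-\varepsilon_j$, shows that for holomorphic $a,b,c$ the classes $a_ib_ic_i$ and $\omega=\eta_ia_i-kha_i$ are independent of $i$. If some $e_{\varepsilon_i}$ has rank at least three, the first statement implies \eqref{eq:eight}. If all have rank two, then $\omega a_j=0$ gives $\eta_ia_ia_j=kha_ia_j$. Multiplying by $\eta_i$ gives $k^2h^2a_ia_j=0$, so $\eta_ia_ia_j=0$. Thus $b_i\wedge a_i\wedge a_j=0$ for all $b$, which again implies \eqref{eq:eight}. We conclude as in Case~2.
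\end{proof}

\subsection{Construction of the surface}

\begin{prop}\label{prop:surface}
There are a smooth projective surface $S$ and a morphism $\phi\colon S\to P^\vee$, of degree one or two onto a nondegenerate surface $Y$ whose dual $Y^\vee$ is a component of $\Delta$, such that
\begin{equation}\label{eq:prym}
V_x\cong H^1(C_x,\Q)^-/H^1(S,\Q)^-,\qquad C_x=\phi^{-1}(x^\perp),
\end{equation}
as variations of Hodge structure. The superscript denotes the anti-invariant part under the covering involution $\iota$ in degree two, and the whole space in degree one. Moreover, $T$ is isomorphic to the subspace of $H^2(S,\Q)^-$ orthogonal to $H=\phi^*\cO(1)$ and to the curves contracted by $\phi$.
\end{prop}
\begin{proof}
Take $s$ as in Proposition~\ref{prop:curve}, and describe a line $\ell$ by two vectors $x,y$ spanning it. The form $\tau_s$ vanishes on the lines through any fixed point. Hence $\tau_s=q(dx,dy)$ for a symmetric form $q$ on $\C^{n+1}/\ell$, and $q$ is the differential of $e_s$. So $q$ is proportional to $\xi^2$ for a hyperplane $\xi\supset\ell$. The kernel of the closed form $\tau_s$ is the foliation $\xi(dx)=\xi(dy)=0$. On a leaf we have $d\xi\wedge dx=d\xi\wedge dy=0$, and the components of $dx$ and $dy$ in $\ker(\xi)/\ell$ form a coframe. By Cartan's lemma $[\xi]$ is constant on the leaf. The leaves have the dimension of the Grassmannian of lines in $\xi$, so $[\xi]$ sweeps out a surface $Y$.

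Let $S'$ be a smooth model of the algebraic closure of $\C(Y)$ in the function field of marked lines. The marked lines over a general point of $S'$ which pass through a general $x\in\xi$ form an irreducible family \cite[Lem.~3.1]{FWZ}, on which $e_s$ is constant. So the hyperplane sections of $S'$ map nontrivially to the fibres of $A$, and $V$ occurs in their first cohomology. Apply the decomposition theorem to $S'\to Y$. By \cite[Thm.~5.5]{Bry}, $\IC(V_\C)$ is the nonconstant constituent of the Radon transform of $\IC(Y,\varrho)$ for a unique irreducible local system $\varrho$ with finite monodromy. By uniqueness $\varrho\cong\bar\varrho$. The surface $Y$ is nondegenerate by (F2). The projective bundle formula for the universal hyperplane section identifies $T=\IH^1(P,V)$ with the primitive part of $\IH^2(Y,\varrho)$.

Let $r$ be the rank of $\varrho$. If $Y^\vee$ is a hypersurface, then $\IC(V)$ has an $r$-dimensional space of vanishing cycles along it, with unipotent monodromy. By (F1), $r=1$. So $\varrho$ is trivial or defines a double cover, and we take for $S$ an equivariant resolution of $Y$ or of this cover.

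It remains to exclude that $Y$ is a cone or a tangent developable. In that case $Y$ is the birational image of a $\PP^1$-bundle with fibre $E$, and a general hyperplane section $C$ is a section. If $\varrho|_E$ had invariants, $\varrho$ would come from the base curve and $\IH^1(C,\varrho)$ would be constant. So it has none. Put $m=\dim\IH^1(E,\varrho)$. Then $\dim\IH^1(Y,\varrho)\leq m$, and $m\geq2$ because $T^{2,0}\neq0$. Let $\beta$ be the sum of the noncontracted branch curves of $\varrho$, each weighted by the codimension of its local invariants. Only the section over a vertex can be contracted, so the Euler characteristic of $E$ gives $\beta\cdot E\geq m+r$. A general osculating hyperplane contains $(n-1)E$ and no component of $\beta$, so $\beta\cdot C\geq(n-1)\beta\cdot E$. Therefore
\[
2n+m\geq\dim\IH^1(C,\varrho)\geq\beta\cdot C-2r\geq(n-1)(m+r)-2r .
\]
This is impossible for $n\geq8$.
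\end{proof}

\subsection{The canonical class}
Let $\bar S$ and $\bar R$ be the normalisations of $Y$ in $\C(S)$ and in $\C(Y)$.

\begin{theo}\label{thm:Ktrivial}
The surface $\bar S$ has at most rational double points, and its minimal resolution is a K3 surface or an abelian surface. In degree two, $\iota$ is anti-symplectic.
\end{theo}
\begin{proof}
By Proposition~\ref{prop:surface}, $H^0(K_S)^-$ is spanned by one form $\tau$. The residue sequence of $C_x$ and Kawamata--Viehweg vanishing give $h^0(K_S+H)^-=n+1$, so
\begin{equation}\label{eq:adjoint}
H^0(K_S+H)^-=\tau\cdot\phi^*H^0(\cO(1)).
\end{equation}
It suffices to show that $\phi$ contracts the divisor of $\tau$. Note that $H^2\geq n-1$.

\emph{Case 1: $Y$ is ruled by lines.} Then $\phi$ has degree two, and $\bar R$ is a $\PP^1$-bundle because $Y$ is not a cone. Let $\cE$ be the anti-invariant part of the direct image of $\omega_S$ on $\bar R$. For any fibre $E$ write $\cE|_E/\text{torsion}=\cO_E(a)$. By Koll\'ar's theorem \cite{Kol}, the first higher direct image of $\cE$ on the base curve is torsion-free. It has rank zero, so $a\geq-1$. Since $H$ is ample and $H\cdot E=1$, the class $H-E$ is nef and big. Hence $H^1(\cE(H-E))=0$, and $H^0(\cE(H))$ surjects onto $H^0(\cO_E(a+1))\neq0$. By \eqref{eq:adjoint}, $a=0$ and $\tau$ generates $\cO_E(a)$. So $\tau$ vanishes on no curve of $\bar S$.

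\emph{Case 2: $Y$ contains only finitely many lines.} We first bound the multiplicities of $\bar S$. Let $C'\subset\bar R$ be a general hyperplane section through a point $o\in Y$. It is integral, and so is its strict preimage in $S$. The products of $\tau$ with the linear forms vanishing at $o$ are adjoint forms for this preimage. Its geometric genus, or the anti-invariant part of it, is therefore at most one less than that of $C_x$. Let $\delta\geq1$ be the delta invariant of $C'$ at a singular point of $\bar R$. In degree one we get $\delta=1$. In degree two, $C'$ has at most $\delta+1$ branches there, and the Hurwitz formula gives $\sum(\delta-1)/2\leq1$. Thus $\bar R$ has multiplicity at most $4$, and $\bar S$ at most $8$. So each fundamental cycle $Z_0$ of $S\to\bar S$ has $Z_0^2\geq-8$.

Suppose that $\tau$ vanishes on a noncontracted curve $E$, and let $p\in E$ be general. By \eqref{eq:adjoint} the $\iota$-orbit of $p$ fails to impose independent conditions on $K_S+H$. Let $Z$ be a minimal subset with this property. Reider's method \cite{Rei} gives a rank two bundle with a section vanishing at $Z$, and a destabilising subsheaf $\cO(H-F)$. Here $F$ is effective, contains $Z$, and satisfies $F^2\leq0$ and $(H-F)\cdot F\leq|Z|$. In case of equality the subsheaf is a subbundle, so that $\cO_F(H-F)\cong\cO_F(Z)$. A general hyperplane through $\phi(p)$ cuts $F$ in a finite scheme containing $Z$. Hence $H\cdot F=|Z|$, $F^2=0$ and $\cO_F(H)\cong\cO_F(Z)$. Consequently
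\[
\cO_F(F)\cong\cO_F .
\]
In particular $F$ is nef. Its component through $p$ maps to a line, so it is $E$, as $p$ is general.

Since $H\cdot F\leq2$ and $H^2$ is large, the Hodge index theorem gives $F\cdot Z_0=0$ for every fundamental cycle, and $F\cdot F'=0$ for any two divisors obtained in this way. So $F$ is orthogonal to all components of the divisor of $\tau$, and $K_S\cdot F=0$. By the classification of surfaces with $p_g>0$, the divisor $F$ is supported on fibres of an elliptic fibration. As $\cO_F(F)$ is trivial, $F$ is a sum of full fibres. The general fibre then has degree at most two and maps onto a line. This contradicts the assumption of Case~2.
\end{proof}

From now on $S$ is the minimal resolution of $\bar S$, and $\cC\subset S\times P$ is the universal curve. It is smooth, being a projective bundle over $S$. We regard $V$ as a summand of $H_1(C_x,\Q)$, with intersection form $\langle\ ,\ \rangle$. The inclusion of $\Lambda$ is then determined up to a scalar.

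In degree two we write $R=S/\iota$. This surface is smooth, $H$ descends to it, and $P$ is the complete linear system on $R$ by \eqref{eq:adjoint}. We speak of the \emph{scroll case} if $Y$ is ruled by lines.

\begin{lem}\label{lem:positive}
In degree one, $H$ embeds $\bar S$. If $Z$ is the sum of the fundamental cycles, then $H-Z$ is big and free, and the singular points of $\bar S$ are linearly independent.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:surface}, $\NS(S)_\Q$ is spanned by $H$ and a root lattice of rank at most $19$. Hence every noncontracted curve $\Gamma$ has $H\cdot\Gamma\geq c\sqrt n$ for an absolute constant $c>0$. The Hodge index theorem gives $|Z\cdot\Gamma|=O(1+H\cdot\Gamma/\sqrt n)$. So $H-Z$ is nef and big, and it has large degree on all such curves. The claims follow from \cite{SD,Rei} and Riemann--Roch.
\end{proof}

\section{Vanishing cycles and torsors}

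\subsection{A consequence of smoothness}

\begin{lem}\label{lem:char}
Let $O$ be $P$ or a small ball in $P$. A character $\Lambda\to\Q/\Z$ which kills $\Lambda_\mu$ for all meridians $\mu$ in $O$ factors through $H_1(f^{-1}(O),\Z)$. In particular, the $\Lambda_\mu$ generate $\Lambda$.
\end{lem}
\begin{proof}
By (F1) the character is a section of $R^1f_*(\Q/\Z)$ on the complement $O^\circ$ of a subset of codimension two. The obstruction to lifting it to $H^1(f^{-1}(O^\circ),\Q/\Z)$ lies in the kernel of $f^*$ on $H^2(O^\circ,\Q/\Z)=H^2(O,\Q/\Z)$. This kernel is zero; for $O=P$ we use that $f^*\cO(1)$ is primitive. Since $X$ is smooth and $f$ is equidimensional, the lift extends to $f^{-1}(O)$. The last claim follows from $H_1(X,\Z)=0$.
\end{proof}

\begin{prop}\label{prop:crit}
Let $x\in P$ be any point. Let $\gamma\in\Lambda$ be invariant under the local monodromy group at $x$, and zero in the coinvariants of this group on $V$. Then $\gamma\in\sum\Lambda_\mu$, where $\mu$ runs over the meridians near $x$.
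\end{prop}
\begin{proof}
Let $O$ be a small ball around $x$, so that $f^{-1}(O)$ retracts to the fibre $X_x$. By Lemma~\ref{lem:char} it is enough to show that $\gamma$ vanishes in $H_1(X_x,\Z)$. By assumption it is torsion there.

Integrating the symplectic form over $\gamma$ gives a one-form on $O\cap U$. It is single-valued, so it extends to $O$ by the growth condition in (F1) and Hartogs' theorem. The associated vector field on $f^{-1}(O)$ is tangent to the fibres. Its real flow is a circle action whose orbits represent $\gamma$.

Let $\Gamma\subset\operatorname{Aut}^0(X_x)$ be the Zariski closure of this circle, and let $B\subset X_x$ be a closed orbit of $\Gamma$. As $\Gamma$ is connected and commutative, $B$ is an abelian variety. Suppose that $c\in H_1(B,\Q)$ vanishes in $X_x$. For every $c'\in H_1(\Gamma,\Q)$ the two-cycle swept out by $c$ under $c'$ then vanishes in $X_x$, so it has degree zero for an ample class. The map $H_1(\Gamma,\Q)\to H_1(B,\Q)$ is onto and the ample class is nondegenerate on $B$, so $c=0$. A circle orbit inside $B$ is therefore zero in the torsion-free group $H_1(B,\Z)$. Hence $\gamma=0$ in $H_1(X_x,\Z)$.
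\end{proof}

\subsection{Torsors under the Jacobian}
Let $J$ be the Jacobian of the generic curve of $\cC\to P$. A map of local systems $\Lambda\to H_1(C_x,\Z)$ compatible with \eqref{eq:prym} gives a homomorphism $A\to J$, and so turns the generic fibre of $f$ into a $J$-torsor $X_J$. By (F1) it has \'etale local sections in codimension one. The next lemma is a form of the Artin--Grothendieck description of such torsors; compare \cite[Prop.~6.9]{FWZ}.

\begin{lem}\label{lem:torsor}
Assume that $\phi$ has degree one, or that we are in the scroll case, with $H$ very ample on $\bar R$ and no horizontal branch curve of $\bar S\to\bar R$ a line. Over a general plane $\Pi\subset P$, the torsor $X_J$ parametrises $\alpha$-twisted line bundles of some degree, for a class $\alpha\in\Br(S)$. In particular, along each curve of $\Pi$ the monodromy acts trivially on the components of the N\'eron model of $X_J$.
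\end{lem}
\begin{proof}
Over the generic point of a curve $\Gamma\subset\Pi$, the fibre of $\cC_\Pi$ has a reduced \emph{main} component. Its other components are contracted curves or, in the scroll case for $\Gamma=Y^\vee\cap\Pi$, the preimage of a ruling line. All of them are geometrically irreducible. Moreover, each $C_x$ with $x\in\Pi$ has a reduced component that lies only in the closures of main components. In the scroll case we take the preimage of the section. In degree one we take any noncontracted component: the conormal variety of $Y$ is birational to $Y^\vee$, so the hyperplanes tangent along a curve have codimension at least three.

The field $K=\C(\Pi)$ has $H^3(K,\mathbb G_m)=0$, so the class of $X_J$ in $H^1(K,\Pic)$ comes from some $\alpha\in\Br(\cC_K)$. This class vanishes over the strict henselisation at each $\Gamma$. Hence its residue along each component over $\Gamma$ is pulled back from $H^1(\C(\Gamma),\Q/\Z)$. Let $\chi_\Gamma$ be the residue for the main component. Reciprocity along the reduced component of $C_x$ chosen above shows that the ramifications of the $\chi_\Gamma$ at $x$ add up to zero. By \cite{AM} the $\chi_\Gamma$ are the residues of a class in $\Br(K)$. Subtracting it, we may assume that all $\chi_\Gamma$ vanish.

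On the generic fibre of the $\PP^1$-bundle $\cC_\Pi\to S$, the class $\alpha$ is now ramified at no more than one rational point, because a general ruling line lies in just one hyperplane of $\Pi$. By Faddeev's reciprocity law, $\alpha$ comes from $\Br(\C(S))$. Its residue along $E\times\Gamma$, for $E$ a contracted curve, is pulled back from both factors, hence zero. Thus $\alpha\in\Br(S)$. The components of the N\'eron model are indexed by classes of multidegrees, and the monodromy fixes these.
\end{proof}

Since $K_X$ is trivial and the fibres in (F1) are reduced, their components are those of the N\'eron model of the generic fibre of $f$. They form a torsor under $\Lambda_\mu/(\mu-1)\Lambda$. As $\rho(X)=2$, the monodromy along the corresponding component of $\Delta\cap\Pi$ permutes them \emph{transitively}.

\section{Prym fibrations}

\begin{theo}\label{thm:prym}
For sufficiently large $n$, the map $\phi$ has degree one.
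\end{theo}

Throughout this section we assume to the contrary that there is a sequence of examples of degree two with $n\to\infty$. We pass freely to subsequences.

\subsection{Reduction to one family}
The sublattice of $H^2(S,\Z)$ orthogonal to $T$ is rationally spanned by the invariant lattice of $\iota$ and by the classes $E-\iota E$ of contracted curves, which have bounded square. So the pairs $(S,\iota)$ belong to finitely many families of lattice-polarised surfaces with involution, each parametrised by the period domain of $T$. In the K3 case we fix an invariant ample class and remove the hyperplanes defined by the $(-2)$-classes orthogonal to it. We may assume that there is only one family. There are countably many choices for the class $H$ and for the identification of the two transcendental spaces. As $X$ is very general, each $(S,\iota,H)$ is therefore a very general member of its family.

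The surface $R$, with half of the branch divisor as boundary, is a klt Calabi--Yau pair. By the cone theorem \cite{Tot} we may assume that all the classes $H$ lie in one rational polyhedral cone of semiample classes. Its integral points form a finitely generated monoid. So, numerically, $H=H_1+\sum a_kN_k$, where $H_1$ is the first term of the sequence, the $N_k$ are fixed free classes, and all $a_k\to\infty$. There are three possibilities.
\begin{enumerate}
\item[(A)] The class $N=\sum N_k$ is big.
\item[(B)] $H=H_1+aF$, where $F$ is the fibre of an elliptic fibration of $R$. Its preimage consists of two fibres $\tilde F$ and $\iota\tilde F$ of an elliptic fibration of $S$. As $R\to Y$ is birational, $H\cdot F\geq3$.
\item[(C)] $H=H_1+aF$, where $F$ is the fibre of a ruling of $R$. Its preimage $\tilde F$ is an elliptic curve on which $\iota$ acts as $-1$. The scroll case is the case $H\cdot F=1$.
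\end{enumerate}

A general point of $Y^\vee$ gives a curve with two nodes exchanged by $\iota$. If $\delta$ is the vanishing cycle of one of them, we call $\delta-\iota\delta\in V$ a \emph{nodal cycle}. A simple tangency with a component of the branch curve gives one $\iota$-fixed node. We call its vanishing cycle a \emph{branch cycle} of that component.

\subsection{Construction of a singular curve}

\begin{prop}\label{prop:bad}
For large $n$ there are a point $x\in P$ and, on a nearby smooth curve $C$, classes $\gamma\in V$ and $\zeta\in H_1(C,\Z)$ with the following properties.
\begin{enumerate}
\item Outside the scroll case, $\gamma$ is a nodal cycle. In the scroll case, it is a branch cycle of any prescribed horizontal component.
\item The class $\gamma$ is invariant under the local monodromy group at $x$, and zero in the rational coinvariants.
\item We have $\langle\zeta,\gamma\rangle=\pm1$. For each meridian $\mu$ near $x$, the space $(\mu-1)V$ is either orthogonal to $\zeta$, or spanned by a nodal cycle $e$ with $\langle\zeta,e\rangle$ even.
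\end{enumerate}
\end{prop}
\begin{proof}
For fixed $H$, the topological type of $\cC\to P$ with its involution is constant on a Zariski-open subset of the family. So it suffices to treat the very general members near one special member $S_0$.

\emph{Step 1: the special member.} Choose $v\in H^2(S,\Z)$, with $v\cdot\tilde F=1$ in cases (B) and (C). We call its orthogonal projection $t\in T$ its \emph{$T$-part}. After adding an integral vector of $T$, we may assume that $t\neq0$, and that every nonzero $T$-part of an integral class on the line $\Q t$ has square less than $-2$. As $\dim T\geq3$, there are periods orthogonal to $t$. Take a very general one. It has N\'eron--Severi space $\NS(S)_\Q\oplus\Q t$.

The projection to $\NS(S)_\Q$ of any new $(-2)$-class has positive square. Hence the period belongs to a member $S_0$ of our family, and nef classes remain nef on $S_0$. For the same reason, all curves orthogonal to $N$ or to $\tilde F$ have $T$-part zero. In cases (B) and (C), a line bundle of class $v$ therefore determines a section $D_1$ of the elliptic fibration of $S_0$, with $T$-part $t$.

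\emph{Step 2: a split curve.} We choose a curve $D\subset S_0$ with smooth components, and an $\iota$-stable set $\Sigma$ of ordinary nodes of $D+\iota D$.

In case (A), the class $kN+t$ is nef and big on $S_0$ for large $k$. Let $p$ be a general point, and let $D$ be a general curve through $p$ and $\iota p$ in a large multiple of this class. Put $\Sigma=\{p,\iota p\}$.

In case (B), put $D=D_1+D_2$, where $D_2$ is a general fibre. Let $\Sigma$ consist of $D_1\cap D_2$, $D_1\cap\iota D_2$ and their conjugates.

In case (C), choose locally on the base an origin on a horizontal fixed curve of $\iota$; in the scroll case use the prescribed one. For odd $k$ the multiple $[k]D_1$ does not depend on this choice. It is a global section with $T$-part $kt$. As $t\neq0$, the Betti map of $D_1$ is nonconstant by Manin's theorem, hence generically a submersion. So for every large prime $k$ there is a smooth fibre in which $D_1$ passes transversally through a point of order $k$. In the scroll case put $D=[k]D_1$, and let $\Sigma$ be its intersection with the origin in that fibre. Otherwise take two such primes $k,k'$ and an odd $l>1$ with $l\equiv1\bmod k$ and $l\equiv-1\bmod k'$. Put $D_2=[l]D_1$ and $D=D_1+D_2$. Let $\Sigma$ consist of the resulting transversal points of $D_1\cap D_2$ and $D_1\cap\iota D_2$ and their conjugates.

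In all cases $D$ is independent of $n$, and the normalisation of $D+\iota D$ at its singular points outside $\Sigma$ is connected.

\emph{Step 3: deforming it.} All branches of $D+\iota D$ are smooth. So the $\delta$-constant stratum in the versal deformation of each singular point is smooth, with tangent space given by the conductor \cite{DH}. By connectedness, the conductors at the points outside $\Sigma$ impose independent conditions on the canonical system of $D+\iota D$. The same holds for the subsystem cut out by $|D+\iota D|$, since the one-forms of $S_0$ give a complement and satisfy these conditions. We may take $\iota$-invariants throughout.

By the implicit function theorem, $D+\iota D$ deforms to an invariant curve $C_1$ on every nearby surface, and the deformation admits a simultaneous normalisation outside $\Sigma$. On a very general surface all nodes in $\Sigma$ are smoothed, so $C_1$ is irreducible. Indeed, otherwise one of the curves $D$, $D_1$, $D_1+\iota D_2$ would deform, but all of them have nonzero $T$-part.

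\emph{Step 4: completing it to a member of $P$.} For large $n$ we choose an invariant divisor $C_2$ with $C_x=C_1+C_2\in P$. We choose it in the whole local family, so that its limit on $S_0$ avoids $\Sigma$.

In case (A), let $C_2$ be a general member of its linear system, which is big and free. In cases (B) and (C), the residual system on $R$ has degree at least one, respectively at least zero, on $F$. So it has no higher cohomology on smooth fibres, and for large $a$ its direct image on the base is globally generated. Let $C_2$ be the preimage of a general fibre plus a general member of the remaining system. In case (B) this member has a reduced horizontal component with irreducible preimage. This follows from Bertini's theorem if its degree on $F$ is at least two. If the degree is one, the preimage is a section, and it avoids $\Sigma$ because $D_2$ is general.

In each case there is a loop $\zeta$ on $C_x$ which runs in $C_1$, leaves it through an ordinary node $p\in C_1\cap C_2$, and returns through $\iota p$. In case (B) it runs along the general fibre, the horizontal component and the conjugate fibre, and so passes through one more pair of conjugate nodes. Apart from these nodes it stays in the smooth locus of $C_x$. Lift $\zeta$ to a nearby smooth curve $C$.

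For large $n$, the map $R\to Y$ is an immersion at the images of these nodes and of $\Sigma$. So each pair of nodes on $\zeta$ persists exactly along one smooth branch of $Y^\vee$, whose nodal cycle meets $\zeta$ with intersection number $\pm2$. Along any other branch of $\Delta$ at $x$, the curve degenerates away from $\zeta$. This proves the second part of (3).

\emph{Step 5: the class $\gamma$.} On every branch of $D$, draw a small circle around each point where the limit of $C_x$ on $S_0$ is singular. Transport these circles to $C_x$ and to $C$. Their sum bounds in $C$. The two circles at a node of $D$ in $\Sigma$ cancel. The other circles at $\Sigma$ add up to a nodal cycle, or to a branch cycle in the scroll case. Call this sum $\gamma$, so that (1) holds.

Now $-\gamma$ is the sum of the circles around points outside $\Sigma$. They lie in the smooth locus of $C_x$, so they are invariant under the local monodromy at $x$. By Step~3 they bound discs in the normalisation of $C_1$. Hence $\gamma$ vanishes in $H_1(C_x)$, and (2) follows from the local invariant cycle theorem. Exactly one of $p,\iota p$ specialises to a point of $D$, so exactly one of them lies in these discs. Thus $\langle\zeta,\gamma\rangle=\pm1$.
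\end{proof}

\subsection{Exclusion of degree two}

\begin{proof}[Proof of Theorem \ref{thm:prym}]
Scale $\Lambda$ so that the nodal cycles are primitive elements of $\Lambda$. By Proposition~\ref{prop:bad}\,(3), the form $\langle\zeta,\cdot\rangle$ is even on $\Lambda_\mu$ for all meridians near $x$, and odd on $\gamma$. By Proposition~\ref{prop:crit},
\begin{equation}\label{eq:odd}
\text{no odd multiple of $\gamma$ lies in $\Lambda$.}
\end{equation}
Outside the scroll case this is a contradiction.

In the scroll case a nodal cycle has the form $2\delta$, and the meridian of $Y^\vee$ acts by $u\mapsto u\pm2\langle u,\delta\rangle\delta$. Rescale $\Lambda$ so that $\delta$ is primitive, and localise all lattices at the prime $2$. Then \eqref{eq:odd} says that $\gamma/2\notin\Lambda$ for every branch cycle $\gamma$. We claim that $\Lambda\subset H_1(C,\Z_{(2)})$.

The components of $\Delta$ are $Y^\vee$, the duals of the horizontal branch curves in $\bar R$, and the hyperplanes dual to the singular points of the branch curve. These points have multiplicity at most three, and at most one branch through them is vertical. Modulo two, an anti-invariant class determines an even set of branch points of $C$, and the intersection form counts common elements. The class $\delta$ gives four points. A primitive class $u$ in the Milnor lattice of $C$ at a singular point gives two, at least one of them on a horizontal component. Each horizontal component has large degree, and its branch cycles generate all even subsets of its points. So $\delta$ and each $u$ have odd intersection with some branch cycle $\gamma$. If $u/2$ were in $\Lambda$, the transvection in $\gamma$ would give $\gamma/2\in\Lambda$. Hence every $\Lambda_\mu$ lies in $H_1(C,\Z_{(2)})$, and the claim follows from Lemma~\ref{lem:char}.

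Multiplication by an odd integer now defines a map $\Lambda\to H_1(C,\Z)$ of the original lattices. Along $Y^\vee$ it maps the component group of $A$ onto the component group $\Z\delta/2\Z\delta$ of $J$. The components of the fibre of $f$ are permuted transitively, so the two components of $X_J$ are exchanged. This contradicts Lemma~\ref{lem:torsor}.
\end{proof}

\section{Hyperk\"ahler manifolds of large dimension}

\begin{theo}\label{thm:main}
There is an integer $n_0$ such that every hyperk\"ahler manifold of dimension $2n\geq2n_0$ with $b_2\geq5$ is of $K3^{[n]}$-type or of generalised Kummer type.
\end{theo}

By Theorem~\ref{thm:prym} and Lemma~\ref{lem:positive} we may assume that $Y=\bar S$. Let $\Lambda_1\subset H_1(C,\Z)$ be generated by the vanishing cycles of $Y^\vee$. We scale $\Lambda$ so that these cycles are primitive in $\Lambda$. The Picard--Lefschetz formula then gives $\langle\Lambda,\Lambda_1\rangle\subset\Z$.

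\begin{prop}\label{prop:smooth}
If $S$ is a K3 surface, then $Y$ is smooth.
\end{prop}
\begin{proof}
Let $p$ be a singular point and $p^\perp\subset P$ the dual hyperplane. If $p$ has type $D$ or $E$, the degeneration along $p^\perp$ is locally that of a starred Kodaira fibre, which (F1) excludes. So $p$ has type $A_{k_p-1}$ with $k_p\geq2$. The monodromy is the $k_p$-th power of the transvection in a primitive class $e_p\in H_1(C,\Z)$.

Let $x$ be a general hyperplane through all singular points. By Lemma~\ref{lem:positive} it cuts $Y$ in an integral curve whose only singularities are nodes at these points. Near $x$ the discriminant is thus the union of the $p^\perp$, and we may choose the $e_p$ independent and mutually orthogonal.

The proof of Lemma~\ref{lem:char} also applies to $\cC\to P$, over $P$ or over an affine space. As $\cC$ is simply connected, $H_1(C,\Z)$ is generated by $\Lambda_1$ and the conjugates of the $e_p$. The monodromy on $H_1(C,\Z)/\Lambda_1$ factors through $\pi_1(P\setminus\bigcup p^\perp)$. The hyperplanes are independent, so this group is generated by the meridians at $x$, which fix all $e_p$. Hence $H_1(C,\Z)=\Lambda_1+\sum\Z e_p$. By unimodularity $\langle e_p,\Lambda_1\rangle=\Z$. Therefore $\Lambda\cap\Q e_p=\Z j_pe_p$ for a positive integer $j_p$, and $\Lambda\subset H_1(C,\Z)$ by Lemma~\ref{lem:char}.

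Along $p^\perp$, the component group $j_p\Z/k_p\Z$ of $A$ injects into that of $J$. By Lemma~\ref{lem:torsor} and transitivity it is trivial, so $j_p=k_p$. Proposition~\ref{prop:crit} at $x$ gives $\Lambda\cap\bigoplus\Q e_p=\bigoplus\Z k_pe_p$, and so
\[
H_1(C,\Z)/\Lambda=\bigoplus_p\Z/k_p .
\]
The projection to one summand kills all vanishing cycles over $P\setminus p^\perp$. It therefore defines a cyclic \'etale cover of the part of $\cC$ over $P\setminus p^\perp$, which is an affine bundle over $S\setminus\phi^{-1}(p)$. We obtain a cover of $Y$ of degree $k_p$, branched only at $p$. As $e_p$ generates the local fundamental group, there is a single point over $p$, and it is smooth. The minimal resolution of the cover is a K3 or abelian surface with a symplectic automorphism of prime order that has exactly one fixed point. There is no such automorphism, by the Lefschetz fixed point formulae; see \cite{Nik}.
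\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $S$ is a K3 surface, Propositions~\ref{prop:surface} and~\ref{prop:smooth} give $\dim T=21$. So $b_2(X)=23$, and $X$ is of $K3^{[n]}$-type by \cite[Thm.~1.1]{FWZ}. The remaining case is the following lemma.
\end{proof}

\begin{lem}
If $S$ is an abelian surface, then $X$ is of generalised Kummer type.
\end{lem}
\begin{proof}
Here $\rho(S)=1$ and $\Delta=Y^\vee$. By Lemma~\ref{lem:char} and Lefschetz theory, $\Lambda=\Lambda_1$ is the kernel of $H_1(C,\Z)\to H_1(S,\Z)$. So $A=\ker(J\to S)$.

Each $u\in T=\IH^1(P,V)$ defines a torsion Shafarevich--Tate twist of $f$. It is a projective hyperk\"ahler manifold deformation equivalent to $X$ \cite{AR,Ab}. Its generic fibre differs from that of $f$ by the image of $u$ in $H^1(U,A_{\rm tors})$. By naturality of the Leray sequence of $\cC\to P$, the class $\alpha$ of Lemma~\ref{lem:torsor} changes by the image of $u$ under the surjection
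\[
T\longrightarrow H^2(S,\Q)/\bigl(H^2(S,\Z)+\NS(S)_\Q\bigr)=\Br(S).
\]
So we may assume that $\alpha=0$, that is, $X_J\cong\Pic^d$ over $\Pi$ for some $d$.

This isomorphism also holds over $P$. Indeed, the difference of the two torsors comes from $H^1(U,J_{\rm tors})$, which injects into $H^1(U\cap\Pi,J_{\rm tors})$ by the Lefschetz theorem. As $\IH^1(\Pi,V)=T$ contains no Hodge classes, $A$ has only torsion sections over $\Pi$. Hence $J(\C(\Pi))\otimes\Q/\Z=0$, and the last group injects into $H^1(\C(\Pi),J)$.

The generic fibre of $f$ is thus a fibre of the sum map $\Pic^d\to S$ over a $\C(P)$-point of $S$, and such a point is constant. So $X$ is birational to the Albanese fibre $K_w$ of a moduli space of sheaves on $S$ with Mukai vector $w=(0,H,\chi)$, where we may take $\chi\neq0$. If $w$ were not primitive, $K_w$ would be locally factorial, terminal and singular \cite{KLS,PR}, hence not birational to a hyperk\"ahler manifold \cite{Nam}. So $w$ is primitive, $K_w$ is of generalised Kummer type \cite{Yos}, and so is $X$ \cite{Huy}.
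\end{proof}

Nagai's conjecture concerns the logarithm $N_k$ of the monodromy on $H^k$ in a projective one-parameter degeneration. It predicts that the largest power of $N_{2k}$ which is nonzero is $k$ times that of $N_2$, for $k\leq n$.

\begin{cor}\label{cor:main}
\emph{(i)} Outside the two series there are only finitely many deformation types of hyperk\"ahler manifolds with $b_2\geq5$.

\emph{(ii)} Nagai's conjecture holds for all projective degenerations of hyperk\"ahler manifolds of dimension at least $2n_0$, with no assumption on $b_2$.
\end{cor}
\begin{proof}
For (i), apply \cite{EFGMS} and \cite{EM} in each dimension below $2n_0$. For (ii), the cases $N_2=0$ and $N_2^2\neq0$ are known \cite{KLSV}. In the remaining case the image of $N_2$ is an isotropic plane in a space of signature $(3,b_2-3)$, so $b_2\geq5$. Theorem~\ref{thm:main} applies, and the conjecture holds for the two series by \cite{GKLR}.
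\end{proof}

\end{document}
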